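\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\title[Local filling minimality of the hemisphere]
{Local filling minimality of the hemisphere without topological assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

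\begin{abstract}
We prove that a Riemannian filling of the round sphere, of any dimension and any topology, has at least the volume of the hemisphere whenever its boundary distance functions are uniformly close to those of the hemisphere. We also prove that the round real projective space is a strict local maximum of the systolic ratio, up to homothety, for the uniform topology on distance functions.
\end{abstract}

\maketitle

Unless otherwise stated, manifolds are smooth, compact, connected and of dimension $n\geq 2$. They need not be orientable, and degrees are counted modulo $2$.

\section{Introduction}

Let $\Ss^n\subset\R^{n+1}$ be the unit sphere, with metric $g_0$ and distance $d_0$, and let $\Ss^n_+$ be the closed upper hemisphere, bounded by the equator $\Ss^{n-1}$. A \textit{filling} of $\Ss^{n-1}$ is a smooth Riemannian manifold $(M,g)$ with $\partial M=\Ss^{n-1}$ such that
\[ d_g(\theta,\theta')=d_0(\theta,\theta'),\qquad \theta,\theta'\in\partial M. \]
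Gromov \cite{Gro83} asked whether every filling satisfies $\vol(M,g)\geq\vol(\Ss^n_+)$. For $n=2$ this is the \textit{filling area conjecture}. Gluing opposite boundary points relates it to another classical question: does the round metric of $\RP^n$ maximize the \textit{systolic ratio} $\sys(g)^n/\vol(g)$? Here $\sys(g)$ is the least length of a non-contractible loop.

In dimension two, Pu \cite{Pu52} answered the second question, and his inequality settles the first one for discs. Ivanov \cite{Iva02} gave another proof for discs, and Bangert--Croke--Ivanov--Katz \cite{BCIK05} treated orientable fillings of genus one. In higher dimensions, the systolic inequality is known in the round conformal class \cite{Ber72}. Burago--Ivanov \cite{BI10,BI13} proved that almost flat and almost hyperbolic domains are minimal fillings, but their theorems do not cover the hemisphere.

The local forms of the two questions have also been studied. After the work of \'Alvarez Paiva--Balacheff \cite{APB14}, Abbondandolo--Benedetti \cite{AB23} proved that Zoll contact forms are local maxima of the systolic ratio in the $\mathcal C^3$ topology. This was improved to $\mathcal C^2$ in \cite{ABE}. These theorems apply to the round $\RP^n$, but they fix the manifold and require control on derivatives of the metric. For arbitrary topology, lower semicontinuity of the volume (see Ivanov \cite{Iva98}) gives the expected bound only up to an error. The closest result that we know is due to Z\"ust \cite{Zus21}. It concerns $n=2$ and oriented fillings, or more generally currents, which are close to the hemisphere in $L^\infty(\Ss^1)$. It bounds their area below by $2\pi$, up to an error of higher order in the distance to the hemisphere. To our knowledge, it was open whether the error can be removed, that is, whether the hemisphere is a local minimum. We prove this for Riemannian fillings in every dimension.

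\begin{theorem}
\label{th0}
For every $n\geq2$ there exists $\eps>0$ with the following property. Let $(M,g)$ be a filling of $\Ss^{n-1}$. Assume that for every $x\in M$ there is $y\in\Ss^n_+$ such that
\begin{equation}
\label{eq:hyp}
\sup_{\theta\in\Ss^{n-1}}|d_g(x,\theta)-d_0(y,\theta)|\leq\eps .
\end{equation}
Then $\vol(M,g)\geq\vol(\Ss^n_+)$, with equality if and only if $(M,g)$ is isometric to $\Ss^n_+$.
\end{theorem}

The number $\eps$ depends only on $n$. Nothing is assumed on the curvature or the topology of $M$, which may for instance carry any number of small handles. A more general and quantitative statement is given in \S\ref{ssect:main}, together with its consequence for $\RP^n$.

The proof is built on an idea used by Lefeuvre \cite{Lef20} for marked boundary rigidity, whose origin is in Croke--Dairbekov--Sharafutdinov \cite{CDS00}. Since distances are infima of lengths, the X-ray transform of the difference of two metrics has a sign. A comparison of volumes shows that its integral is quadratic. Hence its $L^1$ norm is quadratic, even when no pointwise Taylor estimate is available. One then concludes by a choice of gauge, injectivity of the X-ray transform and interpolation.

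In our setting the two metrics live on different manifolds. We replace their difference by the strain of a Lipschitz map which almost minimizes a certain defect, and we prove the $L^1$ estimate for this strain (Lemma \ref{lem:L1}). There is no smooth norm to interpolate with, so the estimate only shows that the strain oscillates rapidly in a suitable gauge. We then produce a map with smaller defect by averaging distance functions. Maps of this kind, and the bound of their Jacobian by a trace, come from Burago--Ivanov \cite{BI95,BI10,BI13} and Besson--Courtois--Gallot \cite{BCG95}. On the sphere this bound has error terms. We choose the weight so that the linear error is controlled by an X-ray transform over very short segments, which the $L^1$ estimate allows us to absorb. Improving a small defect by a compactness argument is a scheme familiar from the regularity theory of minimal surfaces.

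\subsection{Preliminaries}

We write $\Ss=\Ss^n$, $|A|$ for the volume of $A\subset\Ss$, and $\omega=\vol(\Ss^{n-1})$. Let $U\Ss$ be the unit tangent bundle and $\varphi_t$ the geodesic flow. The Liouville measure $\mu$ is the product of the volume of $\Ss$ and the uniform probability measure on the fibres. A symmetric $2$-tensor $f$ defines the function $\pi_2^*f(y,v)=f_y(v,v)$ on $U\Ss$, and
\begin{equation}
\label{eq:trace}
\int_{U\Ss}\pi_2^*f\,d\mu=\frac1n\int_\Ss\tr f .
\end{equation}
A tensor is \textit{even} if it is invariant under the antipodal map.

Let $N$ be a closed manifold with a \textit{continuous} Riemannian metric $g$ and a smooth isometric involution $\iota$. A map $F:N\to\Ss$ is \textit{odd} if $F\circ\iota=-F$.

\begin{definition}
\label{def:dom}
Let $\eps>0$. We say that $(N,g,\iota)$ \textit{$\eps$-dominates the sphere} if
\begin{equation}
\label{eq:sys}
d_g(x,\iota x)\geq\pi,\qquad x\in N,
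\end{equation}
and there is an odd continuous map $P:N\to\Ss$ of odd degree such that
\begin{equation}
\label{eq:dom}
d_0(Px,Pz)\leq d_g(x,z)+\eps,\qquad x,z\in N.
\end{equation}
\end{definition}

Condition \eqref{eq:dom} is one-sided, and it says nothing at scales below $\eps$.

\subsection{The X-ray transform}

For $\lambda\in L^1(U\Ss)$, we consider the integrals over great circles and over minimizing segments:
\[ I\lambda(y,v)=\int_0^{2\pi}\lambda(\varphi_t(y,v))\,dt,\qquad
J\lambda(y,y')=\int_0^{r}\lambda(\varphi_t(y,v))\,dt, \]
where $y'=\exp_y(rv)$ and $0<r<\pi$. By polar coordinates and the invariance of $\mu$, every bounded function $w$ on $[0,\pi]$ satisfies
\begin{equation}
\label{eq:santalo}
\iint_{\Ss\times\Ss}w(d_0(y,y'))\,J\lambda(y,y')\,dy\,dy'
=\omega\int_0^\pi w(r)\,r\sin^{n-1}r\,dr\int_{U\Ss}\lambda\,d\mu .
\end{equation}
In particular $J:L^1(U\Ss)\to L^1(\Ss\times\Ss)$ is bounded. We set $I_2=I\pi_2^*$ and $J_2=J\pi_2^*$. Both are bounded on $L^2$.

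\begin{proposition}[Michel \cite{Mic73}; see also \cite{Tsu81}]
\label{prop:michel}
A smooth symmetric $2$-tensor on the round $\RP^n$, $n\geq2$, whose integral along every closed geodesic vanishes is of the form $\mathcal L_\zeta g_0$ for a smooth vector field $\zeta$.
\end{proposition}

The kernel of $I_2$ is invariant under rotations, hence under convolution with smooth functions on $\mathrm{SO}(n+1)$. Therefore an even tensor $f\in L^2$ with $I_2f=0$ is an $L^2$ limit of tensors $\mathcal L_\zeta g_0$, where $\zeta$ is smooth and lifted from $\RP^n$.

\subsection{The normal operator}

We only need one property of the normal operators of the segment transforms, namely their compactness.

\begin{proposition}
\label{prop:compact}
If $f_k\rightharpoonup0$ weakly in $L^2$, then $J_2f_k\to0$ in $L^2(\Ss\times\Ss)$.
\end{proposition}

\begin{proof}
For $0<r<\pi$, put $J_2^rf=\int_0^r(\pi_2^*f)\circ\varphi_t\,dt\in L^2(U\Ss)$. Then
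\[ \|J_2^rf\|^2_{L^2}=2\int_0^r(r-t)\,\langle(\pi_2^*f)\circ\varphi_t,\pi_2^*f\rangle_{L^2}\,dt . \]
In polar coordinates, this shows that $(J_2^r)^*J_2^r$ has an integral kernel bounded by $C\sin^{1-n}d_0(y,y')$. The part of the kernel near its singularities has arbitrarily small operator norm by Schur's test, and the rest is Hilbert--Schmidt. So the operator is compact and $\|J_2^rf_k\|_{L^2}\to0$ for each $r$. Since $\|J_2f_k\|_{L^2}^2=\omega\int_0^\pi\|J_2^rf_k\|_{L^2}^2\sin^{n-1}r\,dr$, dominated convergence concludes.
\end{proof}

\subsection{Main results}
\label{ssect:main}

Theorem \ref{th0} is obtained by applying the next result to a double of the filling.

\begin{theorem}
\label{th1}
For every $n\geq2$ there exist $\eps,C>0$ such that, if $(N,g,\iota)$ $\eps$-dominates the sphere, then
\[ \vol(N,g)\geq\vol(\Ss^n). \]
Equality holds if and only if $(N,d_g)$ is isometric to $(\Ss^n,d_0)$. Moreover, there is an odd $(n+2)$-Lipschitz map $F:N\to\Ss^n$ of odd degree with
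\[ \int_N|F^*g_0-g|_g^2\,d\vol_g\leq C\big(\vol(N,g)-\vol(\Ss^n)\big). \]
\end{theorem}

\begin{corollary}
\label{coro1}
There exists $\eps>0$, depending only on $n$, such that the conclusion of Theorem \ref{th0} holds for every filling at Gromov--Hausdorff distance at most $\eps$ from $\Ss^n_+$.
\end{corollary}

\begin{corollary}
\label{coro2}
There exists $\eps>0$, depending only on $n$, such that every smooth metric $g$ on $\RP^n$ with $\sup|d_g-d_{g_0}|\leq\eps$ satisfies
\[ \frac{\sys(g)^n}{\vol(g)}\leq\frac{\sys(g_0)^n}{\vol(g_0)}, \]
with equality if and only if $g$ has constant curvature. In particular, this holds on a $\mathcal C^0$-neighborhood of the round metric $g_0$.
\end{corollary}

\subsection{Further developments}

Our results are local, and we do not settle the two global questions stated at the beginning. The argument also gives no explicit value of $\eps$, since it uses compactness. An effective version would be a natural next step.

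\section{Technical tools}

In this section $(N,g,\iota)$ $\eps$-dominates the sphere, with $\eps\leq1$, and
\[ \Delta:=\vol(N,g)-|\Ss|. \]
Integrals on $N$ are taken with respect to $d\vol_g$. The positive constants $c,C$, and those implied by $O(\cdot)$, depend only on $n$. A subscript $\eta$ indicates an additional dependence on the parameter $\eta$ introduced in \S\ref{ssect:func}.

\subsection{Reduction of the problem}

We first shorten $d_g$, so that \eqref{eq:dom} becomes two-sided. Set
\[ D(x,z)=\inf_{a,b\in N}\big(d_g(x,a)+d_0(Pa,Pb)+3\eps+d_g(b,z)\big),\qquad d=\min(d_g,D). \]

\begin{lemma}
\label{lem:d}
The function $d$ is an $\iota$-invariant distance. It satisfies $d\leq d_g$, with equality whenever $d<3\eps$, and
\begin{equation}
\label{eq:d}
|d(x,z)-d_0(Px,Pz)|\leq3\eps,\qquad d(x,\iota x)\geq\pi .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:dom}, $d_0(Px,Pz)+\eps\leq D(x,z)\leq d_0(Px,Pz)+3\eps$. Together with \eqref{eq:sys} and \eqref{eq:dom}, this gives \eqref{eq:d}. Clearly $D\geq3\eps$ and $D(x,w)\leq d_g(x,z)+D(z,w)$. Two jumps $(a,b)$ and $(a',b')$ can be merged into one, because
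\[ d_0(Pa,Pb')\leq d_0(Pa,Pb)+d_g(b,a')+\eps+d_0(Pa',Pb'). \]
Thus $D(x,w)\leq D(x,z)+D(z,w)$, and $d$ satisfies the triangle inequality.
\end{proof}

From now on, Lipschitz constants of maps on $N$ refer to $d$. A $K$-Lipschitz map is then also $K$-Lipschitz for $d_g$.

Let $F:N\to\Ss$ be a Lipschitz map of odd degree, and let $a_1,\dots,a_n\geq0$ be the singular values of $dF$. We put $\Jac F=\prod a_i$ and $\dis(dF)^2=\sum(a_i-1)^2$. The \textit{defect} $\delta(F)\geq0$ is defined by
\begin{equation}
\label{eq:defect}
\begin{split}
\delta(F)^2&=\int_N\big(\dis(dF)^2+\Jac F\big)-|\Ss|\\
&=\int_N\dis(dF)^2+\int_\Ss\big(\#F^{-1}(y)-1\big)\,dy .
\end{split}
\end{equation}
The second equality is the area formula. Both terms in the last line are non-negative, since $F$ is onto.

We call $F$ \textit{$K$-admissible} if it is smooth, odd, of odd degree and $K$-Lipschitz, and if its set of critical points has measure zero. We set
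\[ L=n+2,\qquad \delta_*=\inf\{\delta(F):F\text{ is $L$-admissible}\}. \]
Our aim is to prove that $\delta_*^2\leq C\Delta$.

\begin{lemma}
\label{lem:approx}
If $F:N\to\Ss$ is odd, of odd degree and $(n+1)$-Lipschitz, then $\delta_*\leq\delta(F)$.
\end{lemma}

\begin{proof}
Mollify $F$ as an $\R^{n+1}$-valued map, take the odd part and normalize. This gives smooth odd maps $F_j$ with $F_j\to F$ uniformly and $dF_j\to dF$ almost everywhere. As $g$ is continuous, the operator norms satisfy $\limsup\|dF_j\|_{L^\infty}\leq n+1$. We apply Thom's jet transversality theorem to the quotient maps $N/\iota\to\RP^n$. After a $\mathcal C^1$-small perturbation, the critical set of $F_j$ is a finite union of submanifolds of positive codimension.

For large $j$, $F_j$ is $L$-Lipschitz. Indeed, on pairs with $d<3\eps$ we have $d=d_g$ and use the bound on $dF_j$, while on the other pairs we use uniform convergence. Finally $\delta(F_j)\to\delta(F)$ by the first line of \eqref{eq:defect}.
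\end{proof}

Let now $F$ be $2L$-admissible, and let $\delta\geq\delta(F)$. Denote by $G\subset\Ss$ the set of regular values $y$ with a single preimage $x$, for which moreover $\dis(dF_x)<1/2$. Put $E=\Ss\setminus G$. The \textit{strain} of $F$ is the even tensor
\[ f=(F^{-1})^*g-g_0\ \text{ on }G,\qquad f=0\ \text{ on }E. \]
For a regular value $y$ and $v\in U_y\Ss$, we also define
\[ \lambda(y,v)=\sum_{x\in F^{-1}(y)}|dF_x^{-1}v|_g-1 . \]

\begin{lemma}
\label{lem:strain}
We have $|E|+\vol(F^{-1}E)\leq C\delta^2$, $\|f\|_{L^\infty}\leq C$ and $\|f\|_{L^2}\leq C\delta$. Moreover,
\begin{equation}
\label{eq:rho}
\lambda=\tfrac12\pi_2^*f+\rho,\qquad\|\rho\|_{L^1(U\Ss)}\leq C\delta^2,
\end{equation}
and
\begin{equation}
\label{eq:vol}
\Delta=\frac12\int_\Ss\tr f+O(\delta^2)=n\int_{U\Ss}\lambda\,d\mu+O(\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
The set $N'=\{\dis(dF)\geq1/2\}$ has volume at most $4\delta^2$, so $|F(N')|\leq C\delta^2$. The points with several preimages have measure at most $\delta^2$ by \eqref{eq:defect}. With Sard's theorem, this bounds $|E|$. Outside $N'$ we have $\Jac F\geq2^{-n}$, hence
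\[ \vol(F^{-1}E)\leq4\delta^2+2^n\int_E\#F^{-1}(y)\,dy\leq4\delta^2+2^n(|E|+\delta^2). \]

On $G$, the eigenvalues of $f$ are $a_i^{-2}-1$ with $1/2<a_i<3/2$. This gives the bounds on $f$. There we also have $\lambda=(1+\pi_2^*f)^{1/2}-1=\frac12\pi_2^*f+O(|f|^2)$. Since $\Jac F\cdot|dF^{-1}v|\leq(2L)^{n-1}$, the area formula bounds the integral of $\lambda+1$ over the fibres above $E$ by $C\vol(F^{-1}E)$. This proves \eqref{eq:rho}.

Lastly, $\vol(N)=\int_G\det(1+f)^{1/2}+\vol(F^{-1}E)$. Expanding the determinant and using \eqref{eq:trace} and \eqref{eq:rho}, we get \eqref{eq:vol}.
\end{proof}

The next lemma provides the sign of the X-ray transform.

\begin{lemma}
\label{lem:pos}
We have $I\lambda\geq0$ almost everywhere. For almost every $(y,y')\in\Ss\times\Ss$, there exist $x\in F^{-1}(y)$ and $x'\in F^{-1}(y')$ such that
\begin{equation}
\label{eq:arc}
d_g(x,x')\leq d_0(y,y')+J\lambda(y,y').
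\end{equation}
\end{lemma}

\begin{proof}
Let $Z=\{(x,v):x\in N,\ v\in U_{F(x)}\Ss\}$, and let $q$ send $(x,v)\in Z$ to the oriented great circle tangent to $v$. The projection to $N$ identifies $q^{-1}(\gamma)$ with $F^{-1}(\gamma)$, and $\gamma$ is a regular value of $q$ exactly when $F$ is transverse to $\gamma$. So for almost every $\gamma$, the set $F^{-1}(\gamma)$ is a finite union of embedded circles.

The critical set of $F$ is null. By the coarea formula for $q$, it meets $F^{-1}(\gamma)$ in a set of zero length for almost every $\gamma$. By Fubini's theorem, almost every point of almost every $\gamma$ is a regular value of $F$. For $\gamma$ with these three properties, a change of variables gives, for every arc $\alpha\subset\gamma$,
\begin{equation}
\label{eq:length}
\operatorname{length}_g\big(F^{-1}(\alpha)\big)=\int_\alpha\big(1+\lambda(\gamma(t),\dot\gamma(t))\big)\,dt .
\end{equation}

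The map $F^{-1}(\gamma)\to\gamma$ has odd degree, and $\iota$ permutes the components of $F^{-1}(\gamma)$. Two components exchanged by $\iota$ have the same degree, so some component is $\iota$-invariant. It contains a pair $x,\iota x$, and therefore has length at least $2\pi$ by \eqref{eq:sys}. Now \eqref{eq:length} with $\alpha=\gamma$ gives $I\lambda\geq0$.

If the endpoints $y,y'$ of $\alpha$ are regular values, $F^{-1}(\alpha)$ is a compact one-dimensional manifold with boundary $F^{-1}(y)\sqcup F^{-1}(y')$. Both fibres have odd cardinality, so some component joins one to the other. Then \eqref{eq:length} gives \eqref{eq:arc}.
\end{proof}

We can now prove the quadratic estimate, which is the counterpart of the one in \cite{Lef20}.

\begin{lemma}
\label{lem:L1}
If $\Delta\leq\delta^2$, then
\[ 0\leq\int_{U\Ss}\lambda\,d\mu\leq C\delta^2,\qquad\|I_2f\|_{L^1(U\Ss)}\leq C\delta^2 . \]
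\end{lemma}

\begin{proof}
By Lemma \ref{lem:pos}, $\|I\lambda\|_{L^1}=\int I\lambda\,d\mu=2\pi\int\lambda\,d\mu$. This is at most $C\delta^2$ by \eqref{eq:vol}. It remains to write $I_2f=2I\lambda-2I\rho$ and use \eqref{eq:rho}.
\end{proof}

We next choose the gauge. In statements about sequences, $(N_k,g_k,\iota_k)$ $\eps_k$-dominates the sphere, and all the objects above carry an index $k$.

\begin{proposition}
\label{prop:gauge}
Let $F_k$ be $L$-admissible, with $\delta(F_k)\leq\delta_k$ and $\Delta_k\leq\delta_k^2$, where $0<\delta_k\to0$. Along a subsequence, there exist $2L$-admissible maps $\wt F_k$ with $\delta(\wt F_k)\leq C\delta_k$, whose strains satisfy $\wt f_k/\delta_k\rightharpoonup0$ weakly in $L^2$.
\end{proposition}

\begin{proof}
Along a subsequence, $f_k/\delta_k$ converges weakly in $L^2$ to an even tensor $f_\infty$ with $\|f_\infty\|_{L^2}\leq C$. Lemma \ref{lem:L1} gives $I_2f_\infty=0$. By Proposition \ref{prop:michel} and the remark after it, there are smooth vector fields $\zeta_j$, lifted from $\RP^n$, such that $\mathcal L_{\zeta_j}g_0\to f_\infty$ in $L^2$.

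Let $\phi_k$ be the flow of $\zeta_{j(k)}$ at time $\delta_k$, and put $h_k=\phi_k^*g_0-g_0$. If $j(k)\to\infty$ slowly enough, then
\[ \phi_k\to\mathrm{id}\ \text{ in }\mathcal C^1,\qquad h_k/\delta_k\to f_\infty\ \text{ in }L^2 . \]
For large $k$, the map $\wt F_k=\phi_k\circ F_k$ is $2L$-admissible and $\|h_k\|_{L^\infty}\leq1$.

The last term of \eqref{eq:defect} is comparable for $F_k$ and $\wt F_k$, since the Jacobian of $\phi_k$ tends to $1$. Also $\dis(d\wt F_k)\leq\dis(dF_k)+C|h_k|\circ F_k$. Splitting $N_k$ into $F_k^{-1}G_k$ and $F_k^{-1}E_k$, we find
\[ \int_{N_k}|h_k|^2\circ F_k\leq C\|h_k\|^2_{L^2}+C\delta_k^2\leq C\delta_k^2 . \]
Thus $\delta(\wt F_k)\leq C\delta_k$.

On $G_k\cap\phi_k^{-1}\wt G_k$ we have $\phi_k^*\wt f_k=f_k-h_k$. The complement of this set has measure $O(\delta_k^2)$, and both sides are uniformly bounded on it. Hence $\phi_k^*\wt f_k/\delta_k\to0$ in the sense of distributions. Since $\wt f_k/\delta_k$ is bounded in $L^2$ and $\phi_k\to\mathrm{id}$ in $\mathcal C^1$, the claim follows.
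\end{proof}

\subsection{Functional estimates}
\label{ssect:func}

Let $F:N\to\Ss$ be odd, continuous and onto. It has a Borel section $s:\Ss\to N$. Choosing $s$ on a Borel fundamental domain of the antipodal map, we can arrange that $s(-y)=\iota s(y)$. We set
\[ \tau(F)=\sup_{x,z\in N}|d(x,z)-d_0(Fx,Fz)|,\qquad u(y,y')=d(s(y),s(y'))-d_0(y,y'). \]
Then $u$ is symmetric and $|u|\leq\tau(F)$. The triangle inequality and $d(s(y'),\iota s(y'))\geq\pi$ give
\begin{equation}
\label{eq:anti}
u(y,y')+u(y,-y')\geq0 .
\end{equation}

\begin{lemma}
\label{lem:section}
Let $F_k$ be $2L$-admissible with $\delta(F_k)\to0$. Along a subsequence, there is a countable dense set $Y=-Y\subset\Ss$ such that $d_{g_k}(s_k(y),s_k(y'))$ and $d_k(s_k(y),s_k(y'))$ both tend to $d_0(y,y')$ for all $y,y'\in Y$. If moreover $\eps_k\to0$, then $\tau(F_k)\to0$ along a further subsequence.
\end{lemma}

\begin{proof}
We may assume that $\sum\delta(F_k)<\infty$. By Lemma \ref{lem:strain}, $\sum|E_k|$ and $\sum\|J\lambda_k\|_{L^1}$ are finite. So almost every point lies in $G_k$ for all large $k$, and $J\lambda_k\to0$ almost everywhere. By \eqref{eq:arc},
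\begin{equation}
\label{eq:limsup}
\limsup_{k\to\infty}d_{g_k}(s_k(y),s_k(y'))\leq d_0(y,y')
\end{equation}
for almost every pair. Take $Y=\{\pm y_i\}$, where the $y_i$ are independent uniform random points. Almost surely $Y$ is dense and \eqref{eq:limsup} holds for all $y,y'\in Y$ with $y'\neq\pm y$. It then holds for $y'=-y$ as well, by passing through a third point. Since $d_k\leq d_{g_k}$, the matching lower bounds follow from \eqref{eq:anti}.

Suppose that $\eps_k\to0$. By a diagonal extraction, $P_k(s_k(y))$ converges to some $\sigma(y)$ for each $y\in Y$. By \eqref{eq:d}, $\sigma$ preserves distances, so it extends to an isometry of $\Ss$. Given $\beta>0$, choose a finite $\beta$-dense set $Y_\beta\subset Y$. For large $k$, \eqref{eq:d} shows that every $x\in N_k$ satisfies $d_k(x,s_k(y))\leq3\beta$ for some $y\in Y_\beta$. Then $d_0(F_kx,y)\leq6L\beta$. Hence $\limsup\tau(F_k)\leq(6+12L)\beta$, and $\beta$ is arbitrary.
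\end{proof}

The following lemma contains the interpolation step, here between $L^1$ and $L^\infty$.

\begin{lemma}
\label{lem:u}
Let $F$ be $2L$-admissible, $\delta\geq\delta(F)$ and $\tau=\tau(F)$. Then, almost everywhere,
\begin{equation}
\label{eq:upper}
u(y,y')\leq J\lambda(y,y')+2\tau\big(\mathbf 1_E(y)+\mathbf 1_E(y')\big).
\end{equation}
Moreover,
\begin{equation}
\label{eq:uL2}
\|u\|^2_{L^2(\Ss\times\Ss)}\leq\|J_2f\|^2_{L^2}+C\tau\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
On $G\times G$, \eqref{eq:upper} follows from \eqref{eq:arc} and $d\leq d_g$. For almost every pair, \eqref{eq:arc} also gives $J\lambda\geq-\tau$. As $u\leq\tau$, this proves \eqref{eq:upper} outside $G\times G$.

Let $u_+=\max(u,0)$. By \eqref{eq:upper} and Lemma \ref{lem:strain}, $u_+\leq a+b$, where $a=\frac12|J_2f|$, $b\geq0$ and $\|b\|_{L^1}\leq C\delta^2$. Therefore $u_+^2\leq u_+a+\tau b$, which implies $u_+^2\leq a^2+2\tau b$. Finally, \eqref{eq:anti} gives $\|u\|_{L^2}^2\leq2\|u_+\|_{L^2}^2$.
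\end{proof}

We now construct the averaged map. Given $0<\eta<1$, fix a smooth function $\chi:\R\to[0,1]$ with compact support in $(0,\pi)$. We require that $\chi(\pi-r)=\chi(r)$, that $\chi$ be non-decreasing on $[0,\eta]$, and that $\chi=1$ on $[\eta,\pi-\eta]$. Set
\[ \psi(t)=\int_t^{\pi/2}\frac{\chi(r)}{\sin^nr}\,dr,\qquad
w(r)=\frac{\chi'(r)}{\sin^{n-1}r},\qquad m=\omega\int_0^\pi\chi(r)\,dr\geq\omega . \]
The functions $\psi$ and $w$ are smooth and bounded, with bounded derivatives. The reason for this choice is the identity
\begin{equation}
\label{eq:ode}
-\psi''(r)\sin r-n\psi'(r)\cos r=w(r).
\end{equation}
For $y\in\Ss$ and $r=d_0(p,y)$, polar coordinates and an integration by parts also give
\begin{equation}
\label{eq:moments}
\int_\Ss-\psi'(r)\sin r\,dp=m,\qquad\int_\Ss\psi(r)\,p\,dp=\frac mn\,y .
\end{equation}

\begin{lemma}
\label{lem:avg}
There exists $\tau_\eta>0$ with the following property. Let $F:N\to\Ss$ be odd, continuous and of odd degree, with $\tau(F)\leq\tau_\eta$. Set
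\[ \xi(x,p)=d(s(p),x)-d_0(p,Fx), \]
\[ A(x)=\frac1m\int_\Ss w(d_0(p,Fx))\,\xi(x,p)\,dp,\qquad Q(x)=\int_\Ss\xi(x,p)^2\,dp . \]
Then
\begin{equation}
\label{eq:avg}
c\,\delta_*^2\leq\Delta+n\int_NA+C_\eta\int_NQ,
\end{equation}
where $c>0$ depends only on $n$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(F)$ and $B_p=d(s(p),\cdot)$, so that $|\xi|\leq\tau$. Define
\[ V(x)=\int_\Ss\psi(B_p(x))\,p\,dp\in\R^{n+1},\qquad\widehat F=V/|V| . \]
Since $B_p\circ\iota=B_{-p}$, the map $V$ is odd. Fix $x$, and put $y=F(x)$ and $r=d_0(p,y)$. By Taylor's formula and \eqref{eq:moments},
\begin{equation}
\label{eq:V}
V(x)=\frac mn\,y+\int_\Ss\psi'(r)\,\xi\,p\,dp+O_\eta(Q).
\end{equation}
So for small $\tau$ the map $\widehat F$ is well defined, and $\hat y=\widehat F(x)$ satisfies
\[ d_0(y,\hat y)\leq C_\eta Q^{1/2}\leq C_\eta\tau . \]
In particular $\widehat F$ is homotopic to $F$. Let $p^\perp$ be the component of $p$ orthogonal to $\hat y$. Its norm is $\sin d_0(p,\hat y)$.

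\textit{The Lipschitz constant.} Let $z\in N$ and $t=d(x,z)$. Suppose first that $t\leq t_0$, where $t_0$ is small in terms of $\eta$. Then
\[ |\psi(B_p(z))-\psi(B_p(x))|\leq\big(|\psi'(r)|+C_\eta(\tau+t_0)\big)t . \]
By \eqref{eq:moments}, the component of $V(z)$ orthogonal to $\hat y$ has norm at most $(m+C_\eta(\tau+t_0))t$. Also $|V(z)|\geq m/n-C_\eta\tau$ and $d_0(\widehat Fx,\widehat Fz)\leq t_0+C_\eta\tau$. Hence $d_0(\widehat Fx,\widehat Fz)\leq(n+1)t$ if $t_0$ and $\tau$ are small. If $t\geq t_0$, then $d_0(\widehat Fx,\widehat Fz)\leq t+C_\eta\tau\leq2t$ for small $\tau$. Thus $\widehat F$ is $(n+1)$-Lipschitz, and $\delta_*\leq\delta(\widehat F)$ by Lemma \ref{lem:approx}.

\textit{The differential.} By the theorems of Rademacher and Fubini, for almost every $x$ the function $B_p$ is differentiable at $x$ for almost every $p$, with $|dB_p|_g\leq1$. At such a point,
\[ d\widehat F=\frac1{|V|}\int_\Ss\psi'(B_p)\,p^\perp\otimes dB_p\,dp . \]
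The sum of the singular values is a norm, and $\psi'\leq0$. So the singular values $a_i$ of $d\widehat F_x$ satisfy
\[ \sum_ia_i\leq\frac{W(\hat y)}{|V(x)|},\qquad W(y')=\int_\Ss-\psi'(B_p(x))\sin d_0(p,y')\,dp . \]
For small $\tau$, the weight $\psi'(B_p(x))$ vanishes for $p$ in a neighborhood of $\pm y$ whose size depends only on $\eta$. Thus $W$ is smooth near $y$, with Hessian $O_\eta(1)$. Its gradient at $y$ vanishes when $\xi(x,\cdot)=0$, by rotational symmetry, so in general it is $O_\eta(Q^{1/2})$. Therefore
\[ W(\hat y)=W(y)+O_\eta(Q)=m-\int_\Ss\psi''(r)\,\xi\sin r\,dp+O_\eta(Q). \]
On the other hand, \eqref{eq:V} gives
\[ n|V(x)|\geq n\langle V(x),y\rangle=m+n\int_\Ss\psi'(r)\,\xi\cos r\,dp+O_\eta(Q). \]
Dividing and using \eqref{eq:ode}, we obtain
\begin{equation}
\label{eq:kappa}
\sum_ia_i\leq n\kappa,\qquad\kappa=1+A+C_\eta Q .
\end{equation}
Note that $(\kappa-1)^2\leq C_\eta Q$, and that $1/2\leq\kappa\leq3/2$ for small $\tau$.

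\textit{The Jacobian.} The numbers $b_i=a_i/\kappa$ lie in $[0,n]$ and have sum at most $n$. On $(0,n]$ we have $\log b\leq b-1-(b-1)^2/(2n^2)$, hence $\prod b_i\leq1-c\sum(b_i-1)^2$. Also $\sum(a_i-1)^2\leq2\kappa^2\sum(b_i-1)^2+2n(\kappa-1)^2$. After decreasing $c$, so that in particular $c\leq1$, we get
\[ \Jac\widehat F+c\,\dis(d\widehat F)^2\leq\kappa^n+C(\kappa-1)^2\leq1+nA+C_\eta Q . \]
We integrate over $N$ and subtract $|\Ss|$. By \eqref{eq:defect}, the left side becomes at least $c\,\delta(\widehat F)^2$. This proves \eqref{eq:avg}.
\end{proof}

\section{End of the proof}

It remains to estimate the two error terms of \eqref{eq:avg} for a map in the gauge of Proposition \ref{prop:gauge}. The quadratic term will be negligible, and the linear one will be bounded above by a small multiple of the squared defect.

\begin{proof}[Proof of Theorem \ref{th1}]
We first show that $\delta_*^2\leq C\Delta$ when $\eps$ is small. If this fails, then for each $k$ there is $(N_k,g_k,\iota_k)$ which $\frac1k$-dominates the sphere and satisfies
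\begin{equation}
\label{eq:contra}
\delta_*^2>k\Delta .
\end{equation}
We drop the index $k$. The parameter $\eta$ is fixed, and will be specified below in terms of $n$ only. The notation $o(\cdot)$ refers to $k\to\infty$ along subsequences.

By \eqref{eq:d}, $\tau(P)\leq3/k$. So Lemma \ref{lem:avg} applies to $P$ for large $k$. It shows that $\delta_*$ is finite and that
\[ c\,\delta_*^2\leq\Delta+\frac{C_\eta}k\big(|\Ss|+\Delta\big). \]
With \eqref{eq:contra}, this gives $\delta_*\to0$. Moreover $\delta_*>0$. Otherwise \eqref{eq:vol} would give $\Delta=0$, contrary to \eqref{eq:contra}.

Take $L$-admissible maps with defect at most $2\delta_*$, and apply Proposition \ref{prop:gauge}. We obtain $2L$-admissible maps $F$ such that
\[ \delta(F)\leq\delta:=C_1\delta_*,\qquad f/\delta\rightharpoonup0, \]
where $C_1\geq1$ depends only on $n$. In particular $\Delta\leq\delta^2$. By Lemma \ref{lem:section}, $\tau=\tau(F)\to0$. Proposition \ref{prop:compact} and \eqref{eq:uL2} then yield
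\begin{equation}
\label{eq:small}
\|u\|_{L^2}=o(\delta).
\end{equation}

We apply Lemma \ref{lem:avg} to $F$. For $y\in\Ss$ we have $\xi(s(y),p)=u(y,p)$. The section $s$ parametrizes $F^{-1}G$, with volume element $\det(1+f)^{1/2}dy$. The rest of $N$ has volume $O(\delta^2)$, and $|\xi|\leq\tau$ there. Thus
\begin{equation}
\label{eq:Q}
\int_NQ\leq C\|u\|^2_{L^2}+C\tau^2\delta^2=o(\delta^2).
\end{equation}
In the same way, since $\det(1+f)^{1/2}=1+O(|f|)$,
\[ \int_NA=\frac1m\iint w(d_0(y,p))\,u(y,p)\,dy\,dp+O_\eta\big(\|u\|_{L^2}\|f\|_{L^2}+\tau\delta^2\big). \]
The remainder is $o(\delta^2)$ by \eqref{eq:small}.

Write $w(r)=w_+(r)-w_+(\pi-r)$, where $w_+=w\mathbf 1_{[0,\eta]}\geq0$. By \eqref{eq:anti} and the change of variable $p\mapsto-p$, the contribution of $-w_+(\pi-r)$ to the double integral is at most that of $w_+(r)$. Using successively \eqref{eq:upper}, \eqref{eq:santalo} and Lemma \ref{lem:L1}, we find
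\begin{align*}
\int_NA&\leq\frac2m\iint w_+(d_0(y,p))\,u(y,p)\,dy\,dp+o(\delta^2)\\
&\leq\frac2m\iint w_+(d_0(y,p))\,J\lambda(y,p)\,dy\,dp+o(\delta^2)\\
&=\frac{2\omega}m\int_0^\eta r\chi'(r)\,dr\int_{U\Ss}\lambda\,d\mu+o(\delta^2)\\
&\leq C\eta\,\delta^2+o(\delta^2).
\end{align*}
In the last line we used $m\geq\omega$ and $\int_0^\eta r\chi'(r)\,dr\leq\eta$, so that $C$ does not depend on $\eta$.

Inserting this, \eqref{eq:Q} and \eqref{eq:contra} into \eqref{eq:avg}, we reach
\[ c\,\delta_*^2\leq\Big(\frac1k+C_2\eta+o(1)\Big)\delta_*^2, \]
where $c$ and $C_2$ depend only on $n$. If $\eta$ was chosen with $C_2\eta\leq c/2$, this is absurd for large $k$.

We have proved that $\delta_*^2\leq C\Delta$, and in particular $\Delta\geq0$. If $\Delta>0$, take an $L$-admissible map with $\delta(F)^2\leq2C\Delta$. It satisfies the last assertion of the theorem, because $|F^*g_0-g|_g\leq C\dis(dF)$.

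If $\Delta=0$, then $\delta_*=0$. We apply the first part of Lemma \ref{lem:section} to a minimizing sequence on the fixed manifold $N$. After a diagonal extraction, the sections $s_k$ converge on $Y$. The limit extends to a distance-preserving map $s:(\Ss,d_0)\to(N,d_g)$ with $s(-y)=\iota s(y)$. By invariance of domain its image is open and closed, so $s$ is an isometry, and we may take $F=s^{-1}$. Conversely, isometric manifolds have the same volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th0}]
For $x\in M$, define
\[ z(x)=\frac n\omega\int_{\Ss^{n-1}}\cos\big(d_g(x,\theta)\big)\,\theta\,d\theta\in\R^n,\qquad
\hat z=\frac z{\max(1,|z|)}, \]
and $P_0=(\hat z,\sqrt{1-|\hat z|^2})$. The map $P_0:M\to\Ss^n_+$ is continuous. For the hemisphere itself this construction gives the identity. Hence $P_0$ is the identity on $\partial M$, and $d_0(P_0x,y)\leq C\sqrt\eps$ when $x,y$ are as in \eqref{eq:hyp}.

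Extending segments up to the equator, one sees that
\[ d_0(y,y')=\sup_{\theta\in\Ss^{n-1}}|d_0(y,\theta)-d_0(y',\theta)|,\qquad y,y'\in\Ss^n_+ . \]
Together with \eqref{eq:hyp}, this gives
\begin{equation}
\label{eq:P0}
d_0(P_0x,P_0x')\leq d_g(x,x')+C\sqrt\eps .
\end{equation}

Take two copies $M_\pm$ of $M$, and glue $\theta\in\partial M_+$ to $-\theta\in\partial M_-$. The metric induced on $\partial M$ is round. So, with normal collars, we obtain a smooth closed manifold $N$ with a continuous metric. Exchanging the copies defines a smooth isometric involution $\iota$. A path between two boundary points can be replaced by a path in the boundary without increasing its length. Thus each copy is isometrically embedded, and
\[ d_g(x_+,x'_-)=\min_{\theta\in\Ss^{n-1}}\big(d_g(x,\theta)+d_g(-\theta,x')\big). \]
Taking $x'=x$ gives \eqref{eq:sys}.

The map $P(x_\pm)=\pm P_0(x)$ is well defined, continuous and odd. Its degree, computed at the north pole, is that of $P_0$ as a map of pairs, which is odd. By \eqref{eq:P0} and the last formula, $N$ $C\sqrt\eps$-dominates the sphere. Theorem \ref{th1} gives $2\vol(M,g)\geq\vol(\Ss^n)$ for small $\eps$.

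If equality holds, $N$ is isometric to $\Ss^n$. The isometrically embedded sphere $\partial M_+$ is then a great sphere, and $M_+$ is one of the two hemispheres it bounds. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro1}]
Otherwise, there are fillings $M_k$ which violate the conclusion, and maps $M_k\to\Ss^n_+$ whose distortion of distances tends to $0$. Along a subsequence, their restrictions to the boundary converge uniformly to an isometric embedding $\Ss^{n-1}\to\Ss^n_+$. Two points of $\Ss^n_+$ at distance $\pi$ lie on the equator, so this embedding is an element of $\mathrm O(n)$. Composing the maps with its inverse, we see that \eqref{eq:hyp} holds for large $k$. This contradicts Theorem \ref{th0}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro2}]
Cut a projective line into four arcs of $g_0$-length $\pi/4$, and replace each by a $g$-minimizing path with the same endpoints. For small $\eps$, the arc and the path lie in a common $g_0$-ball of radius less than $\pi/2$. So the new loop is non-contractible, and $\sys(g)\leq\pi+4\eps$. The metric $g'=(\pi/\sys(g))^2g$ therefore has systole $\pi$ and satisfies $d_{g_0}\leq d_{g'}+3\eps$.

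Lift $g'$ to a metric $\wt g$ on $\Ss^n$, and let $\iota$ be the antipodal map. Then \eqref{eq:sys} holds. A $g'$-path of length at most $1$ stays in the $g_0$-ball of radius $1+3\eps<\pi/2$ about its origin. Hence $d_0\leq d_{\wt g}+3\eps$ on pairs with $d_{\wt g}\leq1$. Cutting a minimizing path into four pieces gives $d_0\leq d_{\wt g}+12\eps$ when $d_{\wt g}\leq4$, and this is trivial when $d_{\wt g}>4$.

Theorem \ref{th1}, with $P=\mathrm{id}$, now gives $\vol(g')\geq\vol(g_0)$. Equality forces $g$ to have constant curvature. Conversely, a metric of constant curvature on $\RP^n$ is isometric to a multiple of $g_0$.
\end{proof}

\end{document}
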